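\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\DM}{\mathrm{Diff}^1_\omega(M)}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title[Bernoulli diffeomorphisms are dense on surfaces]{Bernoulli diffeomorphisms are $C^1$ dense among area-preserving maps of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every area-preserving diffeomorphism of a closed oriented surface is a $C^1$ limit of area-preserving $C^1$ diffeomorphisms which are Bernoulli with respect to the area. It follows that the typical one is weakly mixing. The main step shows that every such diffeomorphism becomes uniformly hyperbolic, with singularities, after a perturbation of arbitrarily small Lipschitz norm.
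\end{abstract}

\maketitle

\section{Introduction}

This article concerns the statistics of Lebesgue almost every orbit for $C^1$ maps of a closed, connected, oriented surface $M$ with an area form $\omega$. In the $C^0$ topology the picture is well understood. A typical volume-preserving homeomorphism is ergodic \cite{OU}. For a typical continuous map the Birkhoff averages converge almost everywhere \cite{AA}, and the pseudo-physical measures are exactly the limits of periodic measures \cite{CT}. These results come from perturbations which permute or shrink the cells of a fine triangulation. Such perturbations are not $C^1$ small, and much less is known in the $C^1$ topology.

Let $\DM$ be the space of $C^1$ diffeomorphisms preserving $\omega$, with the $C^1$ topology, and let $\Leb$ be the normalized area. A property is \emph{typical} if it holds on a dense $G_\delta$ set. A map is \emph{Bernoulli} if, with respect to $\Leb$, it is measurably isomorphic to a Bernoulli shift. We prove the following.

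\begin{theorem}\label{main}
The Bernoulli diffeomorphisms are dense in $\DM$.
\end{theorem}

Thus any area-preserving map, for instance the identity, an integrable twist map or a standard map, is $C^1$ close to one which is mixing and has positive entropy. By Ruelle's inequality the approximating map has nonzero Lyapunov exponents almost everywhere.

Katok constructed Bernoulli diffeomorphisms on every surface \cite{K}. The closest density results outside the Anosov maps concern a set of positive area only. Liang and Yang proved the $C^1$ density of smooth maps with nonzero exponents on such a set \cite{LY}. Berger and Turaev obtained such a set by a $C^\infty$ small perturbation of any map with an elliptic periodic point \cite{BT}.

Can ``dense'' be replaced by ``typical'' in Theorem \ref{main}? It cannot: by the Ma\~n\'e--Bochi theorem a typical map is Anosov or has zero entropy \cite{B}. A weaker property does pass to typical maps.

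\begin{theorem}\label{main2}
A typical $f\in\DM$ is weakly mixing.
\end{theorem}

In particular $\Leb$ is the only pseudo-physical measure of a typical $f$, in contrast with \cite{CT}. Bonatti and Crovisier proved that typical maps are transitive \cite{BC}. Avila, Crovisier and Wilkinson proved that typical maps of positive entropy are ergodic and weakly mixing, and asked about the remaining ones \cite{ACW}. On a surface these are all the typical non-Anosov maps.

Both theorems rest on the next one. Hyperbolic maps are defined in Subsection \ref{sub-hyp}. They are piecewise smooth, area-preserving, bi-Lipschitz homeomorphisms whose derivative grows at a uniform exponential rate along all orbits, apart from finitely many periodic ones.

\begin{theorem}\label{main3}
For every $f\in\DM$ and $\e>0$ there is a hyperbolic map $g$ such that $g$ and $Dg$ are uniformly $\e$-close to $f$ and $Df$. Every hyperbolic map is Bernoulli.
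\end{theorem}

Among surfaces, only the torus carries Anosov diffeomorphisms. Theorem \ref{main3} is possible because a discontinuous derivative can jump over tangencies. Explicit piecewise linear examples of this effect are known on the torus \cite{CG,ELM}; here it is produced near an arbitrary map. Our results are limited to surfaces and to the area-preserving case, and the diffeomorphisms of Theorem \ref{main} are not claimed to be smoother than $C^1$.

The central ingredient is Proposition \ref{junction}, which turns occasional growth of the derivative into uniform growth. It is used once to prove Theorem \ref{main3}. It is then used infinitely often, with smaller and smaller amplitudes, to repair the damage caused by rounding off the corners.

Section \ref{sec2} contains the definitions and three technical lemmas. In Section \ref{sec3} we show that hyperbolic maps are Bernoulli. Proposition \ref{junction} is proved in Section \ref{sec4}, Theorem \ref{main3} in Section \ref{sec5}, and Theorems \ref{main} and \ref{main2} in Section \ref{sec6}.

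\section{The set-up}\label{sec2}

Fix a Riemannian metric with area form $\omega$, and a finite atlas of area-preserving charts which distort lengths by a factor at most $1.1$ and extend to slightly larger domains. Constants depending only on these choices are \emph{universal}. Tangent planes at nearby points are identified by parallel transport. All self-maps of $M$ preserve $\omega$, and smooth means $C^\infty$. We write $N_s(X)$ for the closed $s$-neighborhood of $X$. We write $\dist_1(f,g)$ for the $C^1$ distance, the derivatives being compared off a closed null set where they may fail to exist.

\subsection{Products of matrices}

For $B\in SL(2,\R)$ with $\|B\|>1$, let $s(B)$ be the most contracted direction and $u(B)$ the image of the most expanded one. Then
\begin{equation}\label{sv}
|Bv|\ge \|B\|\,|v|\sin\angle(v,s(B)),
\end{equation}
and the component of $Bv$ orthogonal to $u(B)$ has length at most $|v|/\|B\|$. Consequently, if $\|A\|\le\La$, then
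\begin{equation}\label{cauchy}
\sin\angle(s(AB),s(B))\le \frac{\La^2}{\|B\|^2},\qquad
\sin\angle(u(BA),u(B))\le \frac{\La^2}{\|B\|^2}.
\end{equation}
We apply this to derivatives, written in positive orthonormal frames.

\begin{lemma}\label{yoccoz}
Given $\La$, $c>0$ and $\la>1$, there are $n_0$, $C$ and $\mu<1$ with the following property. Let $(A_j)_{j\in\Z}$ be a sequence in $SL(2,\R)$ with $\|A_j\|\le\La$ and $\|A_{j+n-1}\cdots A_j\|\ge c\la^n$ for all $j$ and $1\le n\le n_0$. Then there are matrices $L_j$ with $\|L_j^{\pm1}\|\le C$ such that
$$L_{j+1}A_jL_j^{-1}=\operatorname{diag}(\alpha_j,\beta_j),\qquad |\alpha_j|\le\mu,\quad |\beta_j|\ge 1/\mu .$$
\end{lemma}

\begin{proof}
The sequences satisfying the hypothesis form a compact shift-invariant set $\Omega_{n_0}$. These sets decrease to a set $\Omega$ over which the tautological cocycle has uniform exponential growth. By Yoccoz's criterion \cite{Y} such a cocycle is uniformly hyperbolic. Uniform hyperbolicity extends to the compact invariant sets in a neighborhood of $\Omega$, hence to $\Omega_{n_0}$ for large $n_0$. An adapted norm gives the $L_j$.
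\end{proof}

\subsection{Hyperbolic maps}\label{sub-hyp}

We call a bi-Lipschitz homeomorphism $g$ \emph{piecewise smooth} if there are a finite invariant set $P$ and a finite union $S$ of compact Lipschitz arcs, disjoint from $P$, with two properties. The map $g$ is smooth off $S\cup P$; and near each point of $S$ there are finitely many smooth maps such that $g$ agrees at every point with one of them. For $x\notin P$ let $\cD g(x)$ be the set of limits of $Dg(y)$ as $y\to x$ with $y\notin S$. Put $d(x)=\min\{1,\dist(x,S\cup P)\}$.

\begin{definition}\em
A piecewise smooth map $g$ is \emph{$C$-hyperbolic} if
\begin{itemize}
\item[(H1)] $g^{\pm1}$ are $C$-Lipschitz and $\|D^2g(x)\|\le C/d(x)$;
\item[(H2)] $\Leb\{d<s\}\le Cs$ for all $s>0$;
\item[(H3)] $\|A_{n-1}\cdots A_0\|\ge C^{-1}(1+C^{-1})^n$ for all $x\notin P$, $n\ge1$ and all choices of $A_j\in\cD g(g^jx)$.
\end{itemize}
It is \emph{hyperbolic} if it is $C$-hyperbolic for some $C$.
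\end{definition}

\subsection{The triangles}

We use a piecewise affine map of a kind familiar in convex integration, see \cite{Po}. For $i\in\Z/3$ put
$$V_i=2e^{2\pi \sqrt{-1}\, i/3},\qquad Q_i(\tau)=\tfrac12e^{\sqrt{-1}(2\pi i/3+\pi/3+\tau)}.$$
For small $\tau$, the triangle $V_0V_1V_2$ is divided into seven \emph{pieces}: $Q_0Q_1Q_2$, the triangles $V_iV_{i+1}Q_i$, and the triangles $V_iQ_{i-1}Q_i$. Let $\chi_\tau$ fix the $V_i$, send $Q_i(-\tau)$ to $Q_i(\tau)$, be affine on each piece, and be the identity outside the triangle. It preserves the area of the pieces of the first two kinds. By symmetry and conservation of the total area, it preserves that of the other three.

On each piece $D\chi_\tau=I+\tau X+O(\tau^2)$ with $X$ traceless. Moreover $X\ne0$, since the central piece is rotated and every other piece has both a fixed and a moving vertex. A \emph{tile map} is a conjugate of some $\chi_\tau$ by a similarity. Its \emph{tile} is its supporting triangle, and its \emph{size} is $\Lip(\chi_\tau-\mathrm{id})$.

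\begin{lemma}\label{palette}
For $\e>0$ and $n\ge1$ there are $a\in(0,1)$ and a finite set $\cA$ of tile maps of size at most $\e$ with the following property. For any two sets $V,W$ of at most $n$ directions, some $\chi\in\cA$ satisfies $\angle(D\chi\, v,s)\ge a$ on all seven pieces, for all $v\in V$ and $s\in W$.
\end{lemma}

\begin{proof}
Fix $V,W$. Each of the seven matrices $X$ has at most two eigendirections. After conjugating by a rotation, no $s\in W$ is one of them. For small $\tau\ne0$ we then have $D\chi_\tau v\ne s$: by continuity if $v\ne s$, and by the first order term if $v=s$. This condition is open in $(V,W)$, and we conclude by compactness.
\end{proof}

A tile map $\chi(x,y)=(\bar x,\bar y)$ of small size $\e$ can be smoothed. The continuous form $(y-\bar y)\,dx+(\bar x-x)\,d\bar y$ is closed. So it is the differential of a piecewise quadratic $C^1$ function of $(x,\bar y)$, whose Hessian is $O(\e)$. Convolve this generating function with an even smooth kernel of width $w$; this changes a quadratic polynomial only by a constant. The result generates a smooth area-preserving diffeomorphism $\chi^w$ such that
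\begin{equation}\label{smooth}
\Lip(\chi^w-\mathrm{id})=O(\e),\qquad \|D^2\chi^w\|=O(1/w),
\end{equation}
and $\chi^w=\chi$ outside an $O(w)$-neighborhood of the edges of the pieces.

Fix a universal integer $m$ such that, for small $\rho$, any $\rho$-separated subset of $M$ can be colored with $m$ colors, points at distance at most $11\rho$ having different colors. A \emph{correction of size $\e$ and mesh $\rho$} is given by such a colored set together with a tile map for each of its points. This tile map has size at most $\e$, is read in a chart, is centered at the point, and has inradius $2\rho$. Tiles of the same color $i$ are disjoint, so they define a homeomorphism $h_i$. The correction is $h=h_m\circ\cdots\circ h_1$. Replacing every tile map by its smoothing gives, for small $w$, a smooth diffeomorphism $h^w$.

\subsection{A technical lemma}

\begin{lemma}\label{genpos}
Let $G$ be a bi-Lipschitz homeomorphism, $S$ a finite union of compact Lipschitz arcs, and $O$ a neighborhood of $S$. There are smooth diffeomorphisms $\psi$, equal to the identity outside $O$ and arbitrarily $C^\infty$ close to the identity, such that every orbit of $\psi\circ G$ is in $S$ at no more than two times.
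\end{lemma}

\begin{proof}
We work in the Baire space of smooth diffeomorphisms equal to the identity outside $O$. Write $G_\psi=\psi\circ G$. If $\psi$ fails, there are distinct consecutive orbit points $x_0,\dots,x_b$ with $x_0\in S$ such that either $G_\psi x_b=x_0$, or $x_a,x_b\in S$ for some $0<a<b$.

Surround the $x_j$ by small closed balls $B_j$, taken from a countable family, whose doubles are disjoint. The doubles of the balls around points of $S$ are taken inside $O$. For given balls and a given type of failure, the set of $\psi$ having such an orbit in these balls is closed. It suffices to prove that its interior is empty. We compose $\psi$ with diffeomorphisms which are supported in the double of a ball $B_j$ and are small translations near $B_j$.

In the first case translate near $B_0$ by $v$. An orbit as above then requires $v=x-G_\psi^{b+1}x$ for some $x\in S$. The Lipschitz image of $S$ is a null set, so almost every small $v$ works.

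In the second case translate near $B_a$ by $v$ and near $B_b$ by $v'$. The map $(x,y)\mapsto y-G_\psi^ax$ is Lipschitz on the relevant part of $S\times S$. By the area formula, almost every $v$ has finitely many preimages. For such $v$ only finitely many orbits remain, and almost every $v'$ moves all their points at time $b$ off $S$.
\end{proof}

\section{Hyperbolic maps are Bernoulli}\label{sec3}

We combine Hopf's argument with a tail estimate in the style of Sinai and Chernov \cite{SC}. This shows that an invariant set has a boundary of finite length. Since the map is a homeomorphism, that boundary is invariant, and hyperbolicity then forces its length to vanish.

\begin{lemma}\label{hopf}
Let $g$ be $C$-hyperbolic. There are $\delta>0$ and $C'$, depending only on $C$, such that:
\begin{itemize}
\item[(a)] if the orbit of $x$ avoids $S\cup P$ and $\dist(g^nx,g^ny)\le\delta\, d(g^nx)$ for all $n\in\Z$, then $x=y$;
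\item[(b)] for small $\rho$ there is a set $\Gamma_\rho$ with $\Leb(M\setminus\Gamma_\rho)\le C'\rho$ such that every bounded function invariant under a power of $g$ is almost everywhere constant on $\Gamma_\rho\cap Q$, for every ball $Q$ of radius $\delta\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Implied constants depend only on $C$. Suppose the orbit of $x$ avoids $S\cup P$, and put $d_n=d(g^nx)$. Lemma \ref{yoccoz} gives uniformly bi-Lipschitz coordinates $z=(\xi,\eta)$ centered at the points $g^nx$. By (H1), in these coordinates $g$ becomes a map $G_n$ with
\begin{equation}\label{chart}
DG_n(z)=\operatorname{diag}(\alpha_n,\beta_n)+O(|z|/d_n)\qquad\text{for } |z|\le\delta_0d_n .
\end{equation}
Fix $\mu<\mu_1<\nu<1$ and take $\delta_0$ small. Differences of points in these balls which lie in the cone $|\xi|\le|\eta|$ stay in it and are expanded. The analogous statement holds backwards for the other cone. This proves (a).

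Let $\Gamma_\rho=\{x: d_n\ge\rho\nu^{|n|}\text{ for all }n\in\Z\}$. By (H2) its complement has measure $O(\rho)$. Choose $\delta\ll\delta_1\ll\delta_0$. For $x\in\Gamma_\rho$, cut off the nonlinear part of $G_n$ outside the ball in \eqref{chart} and apply the Hadamard--Perron theorem. We obtain graphs $W^s(x)$ over $|\xi|\le\delta_1\rho$ and $W^u(x)$ over $|\eta|\le\delta_1\rho$, with small slopes. Their $n$-th forward, respectively backward, images have diameter $O(\delta_1\rho\mu_1^n)$. So they stay in the balls, and are genuine stable and unstable curves of $g$.

For $x,y\in\Gamma_\rho\cap Q$, the derivatives $Dg^{\pm n}$ at $x$ and $y$ are close for bounded $n$. Hence the axes at $x$ and $y$ are nearly parallel, and $W^s(x)$ meets $W^u(y)$ in a single point $[x,y]$.

We claim that for $x,x'\in\Gamma_\rho\cap Q$ the vertical distances between $W^s(x)$ and $W^s(x')$, above any two values of $\xi$, agree up to a bounded factor. Use the coordinates along the orbit of $x$. Let $\Delta_j,\Delta_j'$ be the differences of the $\eta$-coordinates of the $j$-th images of the two pairs of points, and $\Delta_j^*=\max(|\Delta_j|,|\Delta_j'|)$. Let $n$ be the first time with $\Delta^*_n>\delta_0\rho\nu^n/C_1$, where the large constant $C_1$ keeps all four points in the balls up to time $n$. If there is no such time, both distances are zero. For $j<n$, formula \eqref{chart} gives
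$$\Delta_{j+1}=(\beta_j+O(e_j))\Delta_j,\qquad e_j=\frac{\delta_1\rho\mu_1^j+\Delta_j^*}{\rho\nu^j},$$
and likewise for $\Delta'_j$. The sum of the $e_j$ is small, because $\Delta_j^*/\nu^j$ increases geometrically. So both distances are multiplied by the same number, up to a bounded factor. Finally $|\Delta_n-\Delta_n'|=O(\delta_1\rho\mu_1^n)$ is less than $\Delta_n^*/2$. This proves the claim.

By the claim, the points of $\Gamma_\rho\cap Q$ whose stable curve meets a given ball of radius $s$ form a set of measure $O(s)$. The same holds for unstable curves. Hence the image of $\Leb\times\Leb$ under $(x,y)\mapsto[x,y]$ has bounded density.

Let $\varphi^\pm$ be the forward and backward Birkhoff averages of a continuous function under $g^p$. They agree almost everywhere, so for almost every pair $(x,y)$
$$\varphi^+(x)=\varphi^+([x,y])=\varphi^-([x,y])=\varphi^-(y).$$
These averages are dense in $L^2$ among the $g^p$-invariant functions, which proves (b).
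\end{proof}

\begin{proposition}\label{bern}
A hyperbolic map $g$ is Bernoulli, and its entropy is $h(g)=\lim\frac1n\int\log\|Dg^n\|\,d\Leb$.
\end{proposition}

\begin{proof}
Let $A$ be invariant under $g^p$. Apply Lemma \ref{hopf}(b) with $\rho$ a large multiple of $|v|$. In each chart it gives
$$\int|1_A(x+v)-1_A(x)|\,dx=O(|v|).$$
Thus $A$ has finite perimeter. Its essential boundary $\gamma$, the set of points where both $A$ and its complement have positive upper density, is then countably rectifiable, with length $\ell$ equal to the perimeter \cite[Chapter 3]{AFP}. Since $g$ is bi-Lipschitz, $g^p\gamma=\gamma$.

Near a point outside $P$, the surface is covered by finitely many closed sets on each of which $g$ equals a smooth map. By Baire's theorem we may take each set to be the closure of its interior. Hence, at almost every point of a rectifiable set, the tangential derivative of $g$ is the restriction of an element of $\cD g$.

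So at almost every $x\in\gamma$, the tangential derivatives of all the $g^n$, $n\in\Z$, come from one sequence $A_j\in\cD g(g^jx)$. By (H3) and Lemma \ref{yoccoz}, the stretching factors of $g^n$ and $g^{-n}$ along $\gamma$ have a sum at least $c\mu^{-n}$, for a constant $c>0$. For $n$ a multiple of $p$, the area formula gives $2\ell\ge c\mu^{-n}\ell$. Hence $\ell=0$, and since $M$ is connected, $A$ is trivial. All powers of $g$ are therefore ergodic.

We now use Pesin theory with singularities \cite[Parts II--IV]{KS}. It applies when the derivatives are bounded, the second derivatives are bounded by a power of $1/d$, and $\Leb\{d<s\}$ is bounded by a power of $s$; this is ensured by (H1) and (H2). It gives Pesin's entropy formula. It also states that, when the exponents are nonzero, each ergodic component is a finite union of cyclically permuted sets on which the return map is Bernoulli. The exponents are nonzero by (H3), and the proposition follows.
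\end{proof}

Let $\cP_0$ be a smooth triangulation, and obtain $\cP_{j+1}$ from $\cP_j$ by dividing each triangle into four, so that $\operatorname{diam}\cP_j=O(2^{-j})$. We use the following facts of Ornstein theory \cite{O}. If $g$ is Bernoulli, each process $(g,\cP_j)$ is finitely determined. This means that ergodic processes which converge to it in finite distributions and in entropy converge to it in the distance $\bar d$. This distance is complete, and a $\bar d$-limit of finitely determined processes is finitely determined. Conversely, $g$ is Bernoulli if all the processes $(g,\cP_j)$ are finitely determined.

\begin{proposition}\label{dbar}
Let $g$ and $g_1,g_2,\dots$ be $C$-hyperbolic for one constant $C$. Suppose that $g_k\to g$ uniformly and $Dg_k\to Dg$ in measure. Then $(g_k,\cP_j)\to(g,\cP_j)$ in $\bar d$ for every $j$.
\end{proposition}

\begin{proof}
The finite distributions converge, since the partitions have null boundaries. As entropy is upper semicontinuous in the distributions, it suffices to prove $\liminf h(g_k,\cP_j)\ge h(g,\cP_j)$.

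By Lemma \ref{yoccoz}, $\log\|Dg^n\|$ differs by a bounded amount from the $n$-th Birkhoff sum of the logarithm of the unstable derivative. So the limit in Proposition \ref{bern} is reached with error $O(1/n)$, uniformly over $C$-hyperbolic maps. Hence $h(g_k)\to h(g)$.

Next fix $i$ and a $C$-hyperbolic map $G$. Let $l(x)$ be the least $l\ge i$ with $\operatorname{diam}\cP_l\le\delta\,d(x)$. Let $\mathcal R$ be the partition which records $l(x)$ and the atom of $\cP_{l(x)}$ containing $x$. By (H2), $\Leb\{l(x)>l\}=O(2^{-l})$ for $l\ge i$. Therefore
$$H(\mathcal R\,|\,\cP_i)\le H(l)+\log4\int(l-i)\,d\Leb\le e_i,$$
where $e_i\to0$ depends only on $C$. By Lemma \ref{hopf}(a), $\mathcal R$ is a generator. Thus $h(G,\cP_i)\ge h(G)-e_i$.

For $i>j$, the difference $h(G,\cP_i)-h(G,\cP_j)$ is the infimum over $n$ of
$$\fr%
ac1nH\Big(\bigvee_{t<n}G^{-t}\cP_i\,\Big|\,\bigvee_{t<n}G^{-t}\cP_j\Big),$$
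so it too is upper semicontinuous. Hence
\begin{align*}
\liminf h(g_k,\cP_j)&\ge h(g)-e_i-\big(h(g,\cP_i)-h(g,\cP_j)\big)\\
&\ge h(g,\cP_j)-e_i .
\end{align*}
Let $i\to\infty$.
\end{proof}

\section{Cancellations can be removed}\label{sec4}

In the next statement the order of the quantifiers matters: $K$ depends only on $\e$, and no constant depends on $\sigma$.

\begin{proposition}\label{junction}
For every small $\e>0$ there is $K\ge2$ with the following property. For all $\La>1$, $c>0$ and $\la>1$ there are $N$, $\theta>0$, $c'>0$ and $\la'>1$ such that the following holds.

Let $F$ be a bi-Lipschitz homeomorphism, smooth off a finite invariant set $P$. Let $Z$ be compact and $0<\sigma<\theta$, with $\dist(Z,P)\ge\sigma/\theta$. Suppose that $\|DF^{\pm1}\|\le\La$, that $\|D^2F\|\le\La/\sigma$ outside $N_\sigma(P)$, and that:
\begin{itemize}
\item[(J1)] $\|DF^n(x)\|\ge c\la^n$ whenever $x\notin P$ and $F^jx\notin Z$ for $0<j<n$;
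\item[(J2)] an orbit segment of at most $N$ points outside $Z$ has at most six points in $N_{3\sigma}(Z)$;
\item[(J3)] if $t_0<\dots<t_6$ satisfy $t_{i+1}-t_i\le N$, all the points $F^{t_i}x$ lie in $N_{3\sigma}(Z)$, and $F^tx\notin Z$ for all other $t\in[t_0,t_6]$, then $\|DF^{t_{i+1}-t_i}(F^{t_i}x)\|\ge2K$ for some $i$.
\end{itemize}
Then there is a correction $h$ of size $\e$ and mesh $\theta\sigma$, supported in $N_{2\sigma}(Z)$, such that $g=F\circ h$ satisfies
$$\|A_{n-1}\cdots A_0\|\ge c'\la'^n\qquad\text{for all }x\notin P,\ n\ge1,\ A_j\in\cD g(g^jx).$$
Moreover $\dist_1(g,F)$ and, for small $w$, $\dist_1(F\circ h^w,F)$ are at most a universal multiple of $\e\sup\|DF\|$.
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} Let $k_0$ be the number of charts. For $\ell=1,\dots,6m$ in turn, let $\cA_\ell$ and $a_\ell$ be given by Lemma \ref{palette} for
$$n_\ell=8^7\Big(1+7k_0\sum_{i<\ell}\#\cA_i\Big)^{6m}.$$
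Put $b=\min_\ell a_\ell/100$ and $K=(4/b)^{12}$. Choose $N$ so that
\begin{equation}\label{N}
c\la^N\ge K,\qquad \sum_{n\ge N}\La^2(c\la^n)^{-2}\le b(2K)^{-13}.
\end{equation}
The number $\theta$ is chosen last, as small as required below. Put $\rho=\theta\sigma$. The last assertion of the proposition follows from \eqref{smooth} for small $\theta$, because $h$ moves points by $O(\rho)$ and $\|D^2F\|\le\La/\sigma$ on its support.

Take a maximal $\rho$-separated subset of $N_\sigma(Z)$ as the set of centers, and color it. However the tile maps are chosen, the interiors of the tiles cover $N_\sigma(Z)$, and the tiles lie in $N_{2\sigma}(Z)$.

\emph{Step 2: blocks and levels.} A \emph{block} is a segment $x,\dots,F^nx$ outside $P$ whose intermediate points avoid $N_\sigma(Z)$, and which either is \emph{long}, meaning $n>N$, or has both ends in $N_{2\sigma}(Z)$. We identify it with $B=DF^n(x)$. It is \emph{strong} if $\|B\|\ge K$ and \emph{weak} otherwise. By (J1) and \eqref{N}, long blocks are strong. By \eqref{cauchy} and \eqref{N}, for a long block the directions $s(B)$ and $u(B)$ are within $b(2K)^{-12}$ of those of its first, respectively last, $N$ steps.

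We shall compare chains with true orbits, as follows. Consider a chain of at most six blocks of length at most $N$, or end pieces of length $N$ of long blocks, separated by jumps of size $O(\rho)$. It stays within $\La^{O(N)}\rho$ of the true $F$-orbit of any point $O(\rho)$-close to one of its points. For small $\theta$ this distance is less than $\sigma$, and everything stays far from $N_\sigma(P)$. So the true orbit avoids $Z$ inside the blocks, and lies in $N_{3\sigma}(Z)$ where they meet. Its derivatives differ from those of the chain by $\La^{O(N)}\theta$, which is as small as we please.

Draw an arrow $z\to z'$ between centers in each of two cases:
\begin{itemize}
\item $\dist(z,z')\le20m\rho$ and $z$ has a smaller color than $z'$;
\item some weak block starts within $20m\rho$ of $z$ and ends within $20m\rho$ of $z'$.
\end{itemize}
By (J3) and the comparison above, a path has at most five arrows of the second kind. So it has at most $6m$ vertices. The \emph{level} of $z$ is the largest number of vertices of a path ending at $z$. Levels increase strictly along arrows.

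\emph{Step 3: the choice of the tile maps.} For a point $y$, call $n\in[1,N]$ a \emph{forward time} if $n=N$, or if $F^ny\in N_{3\sigma}(Z)$ and $F^jy\notin Z$ for $0<j<n$. Define backward times in the same way. By (J2) there are at most eight of each.

Let $z$ be a center of level $\ell$. Let $W(z)$ be the set of directions $s(DF^n(z))$, where $n$ is a forward time and $\|DF^n(z)\|\ge3/2$. Let $V(z)$ be the set of directions
\begin{equation}\label{incoming}
C_1B_1C_2B_2\cdots B_{p-1}C_p\,u(B_p),\qquad 1\le p\le6,
\end{equation}
obtained as follows. The matrices $B_1,\dots,B_p$ are the derivatives of $F$ along consecutive segments of the backward orbit of $z$. The length of each segment is a backward time of its endpoint, and $\|B_p\|\ge3/2$. Each $C_i$ is a product of at most $m$ derivatives of pieces of maps in $\cA_1\cup\dots\cup\cA_{\ell-1}$, read in any of the charts at the corresponding point.

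Both sets have at most $n_\ell$ elements. Read them in a chart around $z$, and put at $z$ the rescaled map of $\cA_\ell$ provided by Lemma \ref{palette}. This defines $h$.

\emph{Step 4: one block.} Fix $x\notin P$ and matrices $A_j\in\cD g(g^jx)$. Then $A_j=DF(h(g^jx))\,C$, where $C$ is a product of $m$ factors, one for each color. Each factor is either the derivative on a piece of a tile containing the current point, in which case we call this tile \emph{active}, or the identity, the current point being in the interior of no tile of that color. As $\e$ is small, $\|C^{\pm1}\|\le2$. Call $j$ a \emph{visit} if some tile is active. At all other times $g^jx\notin N_\sigma(Z)$, $h$ fixes $g^jx$, and $C=I$.

Thus the visits cut the product into blocks separated by matrices $C$. Each of the two end pieces is either a long block or has length at most $N$. Two successive active tiles are joined by an arrow, unless a strong block lies between them. In particular at most five consecutive blocks are weak.

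Consider a visit, with matrix $C$, followed by a block $B$. Let $v$ be the image, just before this visit, of the direction $u(B_0)$, where $B_0$ is the last strong block before it. We claim that
\begin{equation}\label{nocancel}
|BCv|\ge b\|B\|\,|v| .
\end{equation}
This is clear if $\|B\|<2$. Otherwise let $z$ be the center of the last active tile at this visit. All the earlier active tiles since $B_0$ have smaller levels.

Compare the chain since $B_0$ with the backward orbit of $z$, replacing $B_0$ by its last $N$ steps if it is long. We find that the direction entering the tile of $z$ is within $2b$ of a direction \eqref{incoming}. Indeed, the error made by truncating $B_0$ is multiplied by at most $(2K)^{12}$, since the intervening blocks are weak; and all other errors tend to zero with $\theta$. Likewise $s(B)$ is within $2b$ of $W(z)$. The tile map at $z$ has angular margin at least $100b$ in its chart. Hence $\angle(Cv,s(B))\ge20b$, and \eqref{sv} gives \eqref{nocancel}.

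\emph{Step 5: growth.} Put $e=(b/2)^6/2$. Suppose that just after a strong block $B_0$ we have a vector $v=u+y$, where $u$ is a unit vector in $u(B_0)$, $y\perp u$ and $|y|\le e$. Let $T=B_kC_k\cdots B_1C_1$ be the product up to and including the next strong block, so that $k\le6$. Put $\Pi=\prod_{i=1}^k\|B_i\|$.

By \eqref{nocancel}, $|Tu|\ge b^k\Pi$, while $\|T\|\le2^k\Pi$. Hence $|Tv|\ge b^k\Pi/2$. The component of $Tv$ orthogonal to $u(B_k)$ has length at most $2^{k+1}\Pi/K^2$, which is at most $e|Tv|/2$ by the choice of $K$. So $Tv$ is a multiple of a vector of the same form as $v$, and
$$|Tv|\ge\tfrac14b^6\|B_k\|\,|v|\ge\|B_k\|^{1/2}|v|.$$
If $B_k$ has length $n$, then $T$ has length at most $n+5N$, and $\|B_k\|\ge\max(K,c\la^n)$. By induction we obtain exponential growth from the start of the first strong block to the end of the last one. The rate depends only on $K,N,c,\la$. At most $12N$ steps remain, and they only affect $c'$.
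\end{proof}

\section{Hyperbolic maps are dense}\label{sec5}

\subsection{Short periodic orbits}

An elliptic orbit of short period cannot be removed. We turn it into a saddle with many prongs, like a singularity of a pseudo-Anosov map.

Call a bi-Lipschitz homeomorphism $f$ \emph{conical of amplitude $\kappa$} if it is smooth off a finite invariant set $P$, and each orbit in $P$ is of one of two types.
\begin{itemize}
\item $f$ is smooth near the orbit, and the orbit is a hyperbolic saddle.
\item Near the orbit $f=f_*\circ\phi$, where $f_*$ is smooth. In area-preserving coordinates centered at one point of the orbit, with polar form $(r,\vartheta)$, the return map of $f_*$ is a rotation $R$ of order $q\ge3$. Near this point $\phi$ is the time-one map of the Hamiltonian $\kappa r^2\cos q\vartheta$, and near the other points of the orbit it is the identity.
\end{itemize}
By homogeneity $\|D^2f\|=O(1/\dist(\cdot,P))$ near $P$. Note that $\phi$ commutes with $R$.

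Use the local coordinates $(\xi,\eta)=r(\cos\frac{q\vartheta}2,\sin\frac{q\vartheta}2)$, whose derivative has singular values $1$ and $q/2$. The Hamiltonian becomes $\kappa(\xi^2-\eta^2)$, and its flow is a linear saddle. So along orbit segments in the punctured neighborhood,
\begin{equation}\label{prong}
\|D(R\circ\phi)^n\|\ge(2/q)\,e^{\kappa qn}.
\end{equation}
Hence $P$ has a neighborhood $U$ which contains no full orbit outside $P$, and the derivative grows uniformly exponentially along segments in $U\setminus P$.

We shall also replace $\kappa$ by $\kappa\beta$ near such a point, where $\beta$ is a function of $\log r$ bounded by $1$ together with its first two derivatives. There is a constant $C_P$, depending only on $f_*$ and the coordinates, such that for small $\kappa$ this changes $f$ by at most $C_P\kappa$ in $\dist_1$. We may assume that $C_P\kappa$ also bounds the oscillation of $Df$ at the points of $P$.

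\begin{lemma}\label{conical}
For $f\in\DM$, $\e>0$ and $L\ge2$ there is a conical map $f_0$ with $\dist_1(f,f_0)<\e$ and $C_P\kappa<\e$, such that $P$ contains all its periodic points of period at most $L$.
\end{lemma}

\begin{proof}
Smooth maps are dense in $\DM$ \cite{Z}. By Robinson's theorem \cite{R} we may assume that $f$ is smooth, that the set $P$ of points of period at most $L$ is finite, and that their multipliers are not roots of unity of order at most $L$. Near a point of $P$ fixed by $f^j$, with $j\le L$, the map $f^j-\mathrm{id}$ is bi-Lipschitz. So a perturbation which is small in $\dist_1$ and keeps these orbits creates no other point of period at most $L$.

By cutting off a generating function, we make the return map near one point of each elliptic orbit linear, with a multiplier which is a root of unity of order $q>L$. We then compose with the time-one map of a cut-off of $\kappa r^2\cos q\vartheta$, for small $\kappa$.
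\end{proof}

\subsection{Towers}

The next lemma is a version of the marker lemmas of \cite{L,BC}.

\begin{lemma}\label{marker}
Let $f_0$ be conical, with $P$ containing all points of period at most $9n$, and fix an open cover of $M\setminus P$. There is a finite union $\Sigma\subset M\setminus P$ of closed discs such that:
\begin{itemize}
\item the sets $\Sigma,f_0\Sigma,\dots,f_0^n\Sigma$ are pairwise disjoint;
\item each component of $\Sigma$ lies in an element of the cover;
\item every orbit outside $P$ meets $\inte\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $M\setminus U$ by compact sets $X_1,\dots,X_k$ in $M\setminus P$. Take them so small that any $9n+1$ consecutive iterates of $X_i$ are disjoint, and that $f_0^jX_i$ lies in an element of the cover for $|j|\le9n$. We build $\Sigma$ inductively, from round discs in charts, each disjoint from its first $9n$ iterates. We keep the first two properties, and arrange that each point of $X_1\cup\dots\cup X_i$ has an iterate $f_0^j$ in $\inte\Sigma$ with $|j|\le3n+1$.

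Suppose this is done for $i-1$. Enlarge the radii slightly so that no orbit segment of $6n+3$ points meets the boundary circles three times. This is possible because the three circles would be distinct, and the triple of their radii would lie in a Lipschitz image of a surface, a null set of $\R^3$.

Let $Y$ be the compact set of points of $X_i$ with no iterate in $\inte\Sigma$ for $|j|\le3n+1$. A point of $Y$ visits $\Sigma$ at most twice in this range. So it avoids $\Sigma$ during one of the three disjoint intervals $[s-n,s+n]$, where $s\in\{0,\pm(2n+1)\}$. Write $Y$ accordingly as a union of three compact sets $Y_s$. The sets $f_0^sY_s$ are disjoint from $f_0^j\Sigma$ for $|j|\le n$. Their iterates of order $0,\dots,n$ are all pairwise disjoint, by the choice of $X_i$. Cover the sets $f_0^sY_s$ by the interiors of very small discs, and add these to $\Sigma$.

This completes the induction. Every orbit outside $P$ meets $M\setminus U$, which gives the last property.
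\end{proof}

\subsection{End of the proof of Theorem \ref{main3}}\label{sub-end3}

\begin{proof}
The last sentence of the theorem is Proposition \ref{bern}. For the first, fix $\e>0$ and let $K$ be given by Proposition \ref{junction}. Put $\tau=\e/K^2$, and let $H$ be an integer with $H\tau$ a large universal multiple of $K^3$.

Take $f_0$ from Lemma \ref{conical} with $L=18H$, and $\Sigma$ from Lemma \ref{marker} with $n=2H$. Choose the cover so that each component $\Sigma_i$ has a neighborhood $O_i$, contained in a chart, on which $\|Df_0^j\|$ varies by a factor less than $2$ for each $j\le2H$. Shrink the $O_i$ so that the \emph{floors} $f_0^j\overline{O_i}$, $0\le j\le2H$, are pairwise disjoint and avoid $P$.

\emph{Creating growth.} We define a perturbation $G$ of $f_0$, and finitely many disjoint compact sets $E_\alpha$ with heights $n_\alpha$, such that
\begin{equation}\label{tower}
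\|DG^{n_\alpha}\|\ge3K\quad\text{on }E_\alpha .
\end{equation}
If $\|Df_0^j\|\ge6K$ somewhere on $O_i$ for some $1\le j\le2H$, we make no change over $O_i$. We take $\Sigma_i$ as one of the $E_\alpha$, with height $j$.

Otherwise $\|Df_0^j\|<6K$ on $O_i$ for all $j\le2H$. Let $(x,y)$ be the coordinates of the chart, let $\zeta$ be a cut-off function supported in $O_i$ and equal to $1$ near $\Sigma_i$, and let $t>0$ be small. Let $\phi_j$ be the time-$\tau$ map of the Hamiltonian
$$t^2\zeta\sin(y/t)\quad\text{for }0\le j<H,\qquad t^2\zeta\cos(y/t)\quad\text{for }H\le j<2H.$$
On $f_0^jO_i$ put $G=f_0^{j+1}\circ\phi_j\circ f_0^{-j}$.

As $t\to0$, the map $G$ tends uniformly to $f_0$, and $\dist_1(G,f_0)=O(K^2\tau\sup\|Df_0\|)=O(\e\sup\|Df_0\|)$. Near $\Sigma_i$ the $\phi_j$ are shears preserving $y$. The first $H$ of them add up to a shear with coefficient $-H\tau\sin(y/t)$, and the last $H$ to one with coefficient $-H\tau\cos(y/t)$. Therefore \eqref{tower} holds with height $H$ on the two sets
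$$\Sigma_i\cap\{|\sin(y/t)|\ge\tfrac12\},\qquad G^H\big(\Sigma_i\cap\{|\cos(y/t)|\ge\tfrac12\}\big).$$
We include both among the $E_\alpha$. Every $G$-orbit which meets $\inte\Sigma$ meets the interior of some $E_\alpha$, at most $H$ steps later.

Let $V\subset U$ be an open neighborhood of $P$ whose closure misses all the floors. By compactness there is $n_1$ such that each point outside $V$ has an $f_0$-iterate of order at most $n_1$, in absolute value, in $\inte\Sigma$. We fix $t$ so small that the same is true for $G$.

\emph{Checking the hypotheses.} The union of the boundaries $\partial E_\alpha$ lies in a finite union of Lipschitz arcs inside the floors. Apply Lemma \ref{genpos} to these arcs, with $\psi$ very close to the identity and equal to it on $V$. Put
$$F=\psi\circ G,\qquad Z=\bigcup_\alpha\big(E_\alpha\cup F^{n_\alpha}E_\alpha\big).$$
Then $\|DF^{n_\alpha}\|\ge2K$ on $E_\alpha$. The intermediate sets $F^jE_\alpha$, $0<j<n_\alpha$, lie at a positive distance from $Z$, since they are in other floors.

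Every point outside $V$ has an $F$-iterate in $Z$ of order at most $n_1+H$. So a segment avoiding $Z$ lies in $V$, apart from a bounded number of steps at its ends. There it is a segment of $f_0$. This gives (J1) for some $c$ and $\la$. Fix $\La\ge\sup\|DF^{\pm1}\|$, large enough for the bound on $D^2F$ near $P$. Proposition \ref{junction} now provides $N$ and $\theta$.

An $F$-orbit meets $\bigcup\partial E_\alpha$ at most twice, so it meets $\partial Z$ at most four times. By compactness, for small $\sigma$, a segment of $6N+1$ points has at most four points in $N_{3\sigma}(Z)\setminus Z$. This gives (J2).

In (J3), it follows that $F^{t_i}x\in Z$ for some $1\le i\le5$. This point is one end of a passage from some $E_\alpha$ to $F^{n_\alpha}E_\alpha$. The other end is in $Z$, and the intermediate points are not in $N_{3\sigma}(Z)$. So the passage is $[t_{i-1},t_i]$ or $[t_i,t_{i+1}]$, and (J3) holds. The remaining hypotheses hold for small $\sigma$.

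Let $h$ be the resulting correction. The map $g=F\circ h$ is piecewise smooth, with $S$ the union of the edges of the pieces, each pulled back by the preceding colors. It satisfies (H3) by the proposition, and (H1) and (H2) for some constant. Finally $\dist_1(g,f)=O(\e\sup\|Df\|)$, and $\e$ is arbitrary.
\end{proof}

\section{The corners can be rounded off}\label{sec6}

A \emph{model} is a pair $(f,h)$ such that $f$ is conical, $h$ is a correction supported off $P$, and $f\circ h$ is hyperbolic. Its \emph{roughness} is
$$\operatorname{rough}(f,h)=\dist_1(f\circ h,f)+\limsup_{w\to0}\dist_1(f\circ h^w,f).$$
Subsection \ref{sub-end3} produced models with $f$ arbitrarily close to a given element of $\DM$, and with arbitrarily small roughness and $C_P\kappa$.

\begin{proposition}\label{stage}
Let $(f,h)$ be a model of amplitude $\kappa$, and let $\e>0$ and $j\ge1$. There is a model $(f',h')$ of amplitude $\kappa/2$, with the same $P$ and the same $f_*$ near $P$, such that
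$$\dist_1(f',f)\le\operatorname{rough}(f,h)+C_P\kappa+\e,\qquad \operatorname{rough}(f',h')\le\e,$$
and the processes $(f'\circ h',\cP_j)$ and $(f\circ h,\cP_j)$ are $\e$-close in $\bar d$.
\end{proposition}

\begin{proof}
We change $g=f\circ h$ three times. Each change is taken from a family of maps which are $C$-hyperbolic with a common constant, and which converge to the previous map as in Proposition \ref{dbar}. So each change can be made as small as we wish in $\bar d$.

\emph{First change: halving the amplitude.} Near each elliptic orbit in $P$, replace the Hamiltonian by $\kappa\beta(\log(r/w))\,r^2\cos q\vartheta$. Here $\beta$ is smooth, takes values in $[1/2,1]$, equals $1$ on $[0,\infty)$, and equals $1/2$ near $-\infty$. Call the new conical map $f_1$. Then $\dist_1(f_1,f)\le C_P\kappa$. For a fixed $\beta$, conditions (H1) and (H2) hold for $f_1\circ h$ uniformly as $w\to0$.

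For (H3), choose $c,\la$ such that growth at rate $2c\la^n$ holds for $g$, and also near $P$ for all constant amplitudes in $[\kappa/2,\kappa]$; this is possible by \eqref{prong}. Let $n_0$ be given by Lemma \ref{yoccoz}. For small $w$, a segment of length at most $n_0$ either is a segment of $g$ or stays near $P$. In the second case $\log r$ varies along it by a bounded amount. If the first two derivatives of $\beta$ are small enough, then by scaling its derivative is close to that for a constant amplitude. Thus all these segments grow at rate $c\la^n$. Lemma \ref{yoccoz} gives (H3) uniformly in $w$. Fix a small $w$ and put $g_1=f_1\circ h$.

\emph{Second change: general position.} Apply Lemma \ref{genpos} to $g_1$ and its singular set $S$, with $\psi$ equal to the identity on a fixed neighborhood of $P$. Put $g_2=\psi\circ g_1$. Conditions (H1) and (H2) are uniform as $\psi\to\mathrm{id}$.

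A segment of bounded length which comes very close to $P$ is a segment of $g_1$. All other segments of that length stay in a compact subset of $M\setminus P$, over which the graph of $\cD g_1$ is compact. As $\psi\to\mathrm{id}$, their sequences of derivatives therefore accumulate only on sequences allowed in (H3) for $g_1$. Lemma \ref{yoccoz} again gives (H3) uniformly. Fix $\psi$ close to the identity.

\emph{Third change: smoothing and repairing.} For a new small parameter $w$ put $F=\psi\circ f_1\circ h^w$. This is a conical map of amplitude $\kappa/2$, and for small $w$ it satisfies the bound required of $\dist_1(f',f)$. It equals $g_2$ outside $Z=N_{C_1w}(S)$, for some $C_1$ independent of $w$.

We apply Proposition \ref{junction} with $\sigma=w$, and with a size small enough to give roughness at most $\e$. By \eqref{smooth} the bounds on the derivatives hold with $\La$ independent of $w$. Condition (J1) holds with $c,\la$ independent of $w$, because a segment avoiding $Z$ is a segment of $g_2$ apart from its first step. So $N$, $\theta$, $c'$ and $\la'$ do not depend on $w$.

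Every orbit of $g_2$ meets $S$ at most twice, and $F\to g_2$ uniformly. By compactness, for small $w$, a segment of $6N+1$ points of $F$ meets $N_{3w}(Z)$ at most twice. Thus (J2) holds and (J3) is vacuous. Also $\dist(Z,P)\ge w/\theta$ for small $w$. We obtain a correction $h'$ of mesh $\theta w$, and we put $f'=F$ and $g'=F\circ h'$.

It remains to check that $g'$ is hyperbolic uniformly in $w$. Implied constants are now independent of $w$. Condition (H3) is given by the proposition. As singular set $S'$ take the union of $S$ and of the pulled-back edges of $h'$. It lies in an $O(w)$-neighborhood of $S$. Outside such a neighborhood $g'=g_2$, and inside it $\|D^2g'\|=O(1/w)$ off $S'$. This gives (H1).

That neighborhood has area $O(w)$. So there are $O(1/w)$ new tiles, and their edges have total length $O(1)$. This gives (H2) for $s\le w$. For $s\ge w$ it follows from $N_s(S')\subset N_{O(s)}(S)$. Finally, $g'\to g_2$ uniformly and $Dg'\to Dg_2$ in measure as $w\to0$.
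\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

\begin{proof}
Let $f\in\DM$ and $\e>0$. Take a model $(f_0,h_0)$ of amplitude $\kappa$ for which $\dist_1(f_0,f)$, the roughness and $C_P\kappa$ are all less than $\e$. For $k\ge1$, obtain $(f_k,h_k)$ from $(f_{k-1},h_{k-1})$ by Proposition \ref{stage}, with tolerance $2^{-k}\e$ and partition $\cP_k$. Then
$$\sum_{k\ge1}\dist_1(f_k,f_{k-1})\le5\e .$$
So $f_k$ converges uniformly to a map $g$, and $Df_k$ converges uniformly on $M\setminus P$. The oscillation of $Df_k$ at $P$ is at most $2^{-k}C_P\kappa$, so the limit derivative extends continuously to $P$. Thus $g$ is a $C^1$ map which preserves $\omega$ and is $6\e$-close to $f$. For small $\e$ it belongs to $\DM$.

The hyperbolic maps $g_k=f_k\circ h_k$ are Bernoulli by Proposition \ref{bern}, and they converge uniformly to $g$. Fix $j$. Passing to a coarser partition does not increase $\bar d$, so the processes $(g_k,\cP_j)$ form a Cauchy sequence in $\bar d$. Their finite distributions converge to those of $(g,\cP_j)$, which is therefore their limit. Hence $(g,\cP_j)$ is finitely determined for every $j$, and $g$ is Bernoulli.
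\end{proof}

\subsection{End of the proof of Theorem \ref{main2}}

\begin{proof}
Let $(\varphi_i)$ be continuous functions which are dense among the functions of mean zero in $L^2$. Let $\mathcal U_l$ be the set of $f\in\DM$ for which there is $n\ge l$ with
$$\Big|\int(\varphi_i\circ f^n)\,\varphi_j\,d\Leb\Big|<\frac1l\qquad\text{for all }i,j\le l .$$
This set is open. It contains every mixing map, so it is dense by Theorem \ref{main}. If $f\in\bigcap_l\mathcal U_l$, a sequence of powers of its Koopman operator tends weakly to zero on the functions of mean zero. Hence $f$ has no nonconstant eigenfunction, that is, $f$ is weakly mixing.
\end{proof}

\end{document}
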